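\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,amsfonts,mathtools}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\TC}{\mathsf{TC}}
\newcommand{\cat}{\mathsf{cat}}
\newcommand{\Lie}{\mathrm{Lie}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Topological complexity of unordered configuration spaces]{Topological complexity of unordered configuration spaces of manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the asymptotic topological complexity of collision-free motion planning for indistinguishable points, in every dimension $d\ge2$. For $n$ points in a $d$-manifold it equals $2(d-1)n+O(d\sqrt{n\log n})$, whatever the manifold. In particular it is asymptotic to $4n$ in three-dimensional space, twice the value found by Farber and Yuzvinsky for labelled points. The proof rests on a new lower bound for topological complexity in terms of support varieties of modular representations. We also treat points of several colours, and higher topological complexity.
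\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Farber's topological complexity $\TC(X)$ counts the continuous rules needed to plan motions in a space $X$ \cite{Far}. The motivating example is that of $n$ robots which move in a manifold $M$ and must not collide. If the robots are labelled, their states form the configuration space $F(M,n)$ of $n$-tuples of distinct points. If they are interchangeable, the states form the unordered configuration space $C(M,n)\coloneqq F(M,n)/\Sym_n$. In between lie the \emph{mixed} configuration spaces $F(M,n)/G$, where $G=\Sym_{n_1}\times\cdots\times\Sym_{n_r}$ and $n=n_1+\cdots+n_r$, which describe robots of $r$ different colours.

For labelled robots in Euclidean space the problem was solved by Farber and Yuzvinsky \cite{FY} and Farber and Grant \cite{FG}: the number $\TC(F(\R^d,n))$ is $2n-2$ for odd $d$ and $2n-3$ for even $d$. The unordered problem is much harder. Its planar case has been settled, as we recall below. An exact formula in all dimensions would solve the immersion problem for real projective spaces, because $C(\R^d,2)\simeq\R P^{d-1}$ (see \cite{FTY}). One can still ask how the complexity grows with the number of robots. For $\R^d$ with $d\ge3$, the bounds in the literature known to us leave a factor of two in the leading term.

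In this paper we find the leading term, for all $d$ and all $M$. Throughout, $M$ is the interior of a compact connected smooth manifold of dimension $d\ge2$, whose boundary may be empty. We assume $n\geq2$, and write $\alpha(n)$ for the number of ones in the binary expansion of $n$. The following upper bounds come from dimension estimates.

\begin{thm}\label{thm:upper}
For every $G\le\Sym_n$ we have
\[\TC(F(M,n)/G)\le 2(d-1)n+2.\]
If $d\ge3$ and $G=\Sym_{n_1}\times\cdots\times\Sym_{n_r}$, then
\[\TC(F(\R^d,n)/G)\le (d-1)(2n-r-1).\]
\end{thm}

Our main result is the corresponding lower bound.

\begin{thm}\label{thm:lower}
Let $G=\Sym_{n_1}\times\cdots\times\Sym_{n_r}$ and $s=\alpha(n_1)+\cdots+\alpha(n_r)$. Then
\[\TC(F(M,n)/G)\ge (d-1)\big(2n-2s-5\sqrt{sn}\,\big).\]
If $n=2^k$, then also
\[\TC(C(M,n))\ge (d-1)(2n-2-k).\]
\end{thm}

\begin{cor}\label{cor:main}
With an absolute implied constant,
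\[\TC(C(M,n))=2(d-1)n+O\big(d\sqrt{n\log n}\,\big).\]
\end{cor}

\begin{cor}\label{cor:colours}
Fix $d\ge3$. For each $n$ divide the points into $r(n)$ non-empty colour classes, and let $G_n\le\Sym_n$ be the group of colour-preserving permutations. Then $\TC(F(\R^d,n)/G_n)\sim 2(d-1)n$ if and only if $r(n)/n\to0$.
\end{cor}

Thus forgetting the labels of many robots in $\R^d$ multiplies the complexity of motion planning by a factor tending to $d-1$.

The closest earlier work concerns $d=2$. Grant and Recio-Mitter \cite{GR} gave bounds for the mixed configuration spaces of the plane, and computed many cases exactly. Bianchi and Recio-Mitter \cite{BR} studied unordered configurations in aspherical surfaces, and Bianchi \cite{Bi1,Bi2} completed the proof that $\TC(C(\R^2,n))=2n-3$. These lower bounds use a theorem of Grant, Lupton and Oprea \cite{GLO} on aspherical spaces, whose input is a pair of subgroups with no non-trivial conjugacy class in common. For $d\ge3$ the spaces are no longer aspherical. Here the available lower bound was the Lusternik--Schnirelmann category, estimated by Roth \cite{Roth}, Karasev \cite{Kar} and Blagojevi\'c, L\"uck and Ziegler \cite{BLZ}. It satisfies
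\[(d-1)(n-\alpha(n))\le\cat(C(\R^d,n))\le(d-1)(n-1),\]
and so accounts for only half of the answer.

Our method replaces the subgroups of \cite{GLO} by modules in characteristic two, and the condition on conjugacy classes by a condition on support varieties (Theorem~\ref{thm:support}). We treat the initial and final configurations differently. On the initial one, cohomology of nearly top degree can be detected with coefficients in a product of Lie modules, whose support variety is very small. The final one is divided into clusters of about $\sqrt{n/s}$ points. This supplies cohomology classes of low degree which cut the remaining support down to the origin.

Several ingredients come from earlier work. The passage from motion planners to equivariant maps follows Schwarz \cite{Sch} and Farber, Grant, Lupton and Oprea \cite{FGLO}. Cutting down a support variety with a complex of modules is a technique of Benson and Carlson \cite{BC}. That Lie modules have small support was shown by Erdmann, Lim and Tan \cite{ELT}; see also \cite{CHN}. The products of spheres in Section~\ref{sec:conf} are classical, and are used for instance in \cite{Hung,Kar}.

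The analogous results for higher topological complexity are stated and proved in Section~\ref{sec:higher}.

\section{Topological complexity and finite covers}\label{sec:tc}

We use the reduced convention. Thus $\TC(X)$ is the least $k$ for which $X\times X$ is a union of open sets $U_0,\ldots,U_k$, each carrying a continuous section of the endpoint map $X^I\to X\times X$. It is a homotopy invariant, and a connected CW-complex satisfies $\cat(X)\le\TC(X)\le2\,\cat(X)\le2\dim X$ \cite{Far}.

In this section $X$ is a connected manifold, $G$ is a finite group and $\tilde X\to X$ is a principal $G$-bundle. Let $\Delta\le G\times G$ be the diagonal.

\begin{defn}
A subgroup of $G\times G$ is \emph{subdiagonal} if it is conjugate in $G\times G$ to a subgroup of $\Delta$.
\end{defn}

The two projections from a subdiagonal subgroup to $G$ are injective, and they differ by an inner automorphism of $G$. The next lemma is standard; compare \cite[Section 2]{FGLO}.

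\begin{lem}\label{lem:join}
If $\TC(X)=k$, then there is a $(G\times G)$-map from $\tilde X\times\tilde X$ to a finite $k$-dimensional $(G\times G)$-CW-complex $Y$ with subdiagonal stabilisers.
\end{lem}

\begin{proof}
Choose a cover $U_0,\ldots,U_k$ with sections $s_i$. Given $(\tilde x,\tilde y)$ lying over $(x,y)\in U_i$, lift the path $s_i(x,y)$ to a path $\gamma$ in $\tilde X$, and write $\tilde x=g\gamma(0)$ and $\tilde y=h\gamma(1)$. The coset $\phi_i(\tilde x,\tilde y)\coloneqq(g,h)\Delta$ does not depend on the lift, and $\phi_i$ is locally constant and equivariant. A partition of unity on $X\times X$ combines the $\phi_i$ into an equivariant map to the join $Y$ of $k+1$ copies of $(G\times G)/\Delta$. The stabiliser of a simplex of $Y$ fixes its vertices, and so is subdiagonal.
\end{proof}

Let $\K$ be an algebraic closure of $\F_2$. Modules over group algebras will be finite-dimensional over $\K$. If $E$ is an elementary abelian $2$-group, then $H^*(E;\K)$ is, naturally in $E$, the ring of polynomial functions on $E_\K\coloneqq E\otimes_{\F_2}\K$. A cohomology class of a group containing $E$ therefore defines a function on $E_\K$ by restriction. The \emph{support variety} of a $\K E$-module $L$ is the closed cone $V_E(L)\subseteq E_\K$ defined by the annihilator of $\Ext^*_{\K E}(L,L)$, with $V_E(0)=\{0\}$. We need the following facts, due to Chouinard, Alperin--Evens, Avrunin--Scott and Carlson.

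\begin{thm}[{see \cite[Chapter 5]{Ben}}]\label{thm:varieties}
Let $H$ be a finite group, and let $E$ range over its elementary abelian $2$-subgroups.
\begin{enumerate}
\item A $\K H$-module $L$ is projective if and only if $V_E(L)=\{0\}$ for all $E$.
\item $V_E(L\otimes L')=V_E(L)\cap V_E(L')$.
\item If $E'\le E$, then $V_{E'}(L)=V_E(L)\cap E'_\K$.
\item Each non-zero $\zeta\in H^\delta(H;\K)$ with $\delta\ge1$ is the Yoneda class of an exact sequence
\[0\to\K\to C^0_\zeta\to C^1_\zeta\to\cdots\to C^{\delta-1}_\zeta\to\K\to0\]
in which $C^i_\zeta$ is projective for $i>0$, and $V_E(C^0_\zeta)$ is the zero set of $\zeta$ in $E_\K$ for all $E$.
\end{enumerate}
\end{thm}

The sequence in (4) is the pushout of a minimal projective resolution $R_*$ of $\K$ along the map $\Omega^\delta\K\to\K$ representing $\zeta$. The kernel of this map is Carlson's module $L_\zeta$, and $C^0_\zeta=R_{\delta-1}/L_\zeta$ has the same support as $L_\zeta$.

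For an $H$-space $Z$ we write $H^*_H(Z;L)$ for Borel cohomology. We say that $u\in H^*(H;L)$ \emph{vanishes on $Z$} if its image in $H^*_H(Z;L)$ is zero, and that it is \emph{non-zero on $Z$} otherwise. A class which is non-zero on $Z$ is non-zero on every space receiving an $H$-map from $Z$. By the K\"unneth theorem, a cross product of classes which are non-zero on an $H_1$-space $Z_1$ and an $H_2$-space $Z_2$ is non-zero on the $(H_1\times H_2)$-space $Z_1\times Z_2$.

\begin{thm}\label{thm:support}
Let $H\le G\times G$, and let $Z$ be an $H$-space admitting an $H$-map to $\tilde X\times\tilde X$. Let $L$ be a $\K H$-module, let $u\in H^N(H;L)$, and let $\zeta_1,\ldots,\zeta_c\in H^*(H;\K)$ be homogeneous of positive degree, where $c\ge0$. Suppose that:
\begin{enumerate}
\item[(a)] $u$ is non-zero on $Z$;
\item[(b)] each $\zeta_i$ vanishes on $Z$;
\item[(c)] for each subdiagonal elementary abelian $2$-subgroup $E\le H$, the origin is the only point of $V_E(L)$ at which all the $\zeta_i$ are zero.
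\end{enumerate}
Then
\[\TC(X)\ge N-\sum_{i=1}^c(\deg\zeta_i-1).\]
\end{thm}

\begin{proof}
We may discard any $\zeta_i$ which is zero. We use Borel hypercohomology, with coefficients in bounded cochain complexes of $\K H$-modules.

Let $\zeta$ be one of the $\zeta_i$, of degree $\delta$, and let $C_\zeta$ be the complex $C^0_\zeta\to\cdots\to C^{\delta-1}_\zeta$. It contains $\K$ as a subcomplex in degree $0$, and the quotient is quasi-isomorphic to $\K$ in degree $\delta-1$. Tensoring with any bounded complex $D$ gives an exact sequence
\[H^{N-\delta}_H(Z;D)\longrightarrow H^N_H(Z;D)\longrightarrow H^N_H(Z;D\otimes C_\zeta).\]
The first map is the cup product with the image of $\zeta$ in $H^\delta_H(Z;\K)$, which is zero by (b). Hence the second map is injective. Put
\[C\coloneqq L\otimes C_{\zeta_1}\otimes\cdots\otimes C_{\zeta_c},\]
and let $u'\in H^N(H;C)$ be the image of $u$ under the inclusion $L\to C$. Applying the injectivity $c$ times and using (a), we find that $u'$ is non-zero on $Z$.

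The complex $C$ is concentrated in degrees $0,\ldots,\ell$, where $\ell=\sum_i(\deg\zeta_i-1)$. For $t>0$, the module $C^t$ is a sum of tensor products each having a projective factor, so it is projective. The module $C^0$ is projective over every subdiagonal subgroup of $H$, by (c) and Theorem~\ref{thm:varieties}(1) and (2). Projective modules over a finite group algebra are injective. It follows that $H^b(H';C^t)=0$ for all $t$, all $b>0$ and all subdiagonal $H'\le H$.

Now let $k=\TC(X)$ and take $Y$ as in Lemma~\ref{lem:join}. The skeletal filtration gives a spectral sequence
\[E_1^{a,b}=\bigoplus_\sigma H^b(H_\sigma;C^t)\ \Longrightarrow\ H^{a+b}_H(Y;C^t),\]
where $\sigma$ runs over representatives of the $H$-orbits of $a$-cells. It shows that $H^i_H(Y;C^t)=0$ for $i>k$. Filtering $C$ by degree, we get $H^i_H(Y;C)=0$ for $i>k+\ell$. But there is an $H$-map $Z\to Y$, so $u'$ is non-zero on $Y$. Therefore $N\le k+\ell$.
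\end{proof}

\section{Configuration spaces and their symmetries}\label{sec:conf}

Here we construct the modules and cohomology classes to which Theorem~\ref{thm:support} will be applied. In this section we also allow $n=1$.

\begin{thm}[Blagojevi\'c--Ziegler \cite{BZ}]\label{thm:model}
The space $F(\R^d,n)$ is $\Sym_n$-homotopy equivalent to a finite free $\Sym_n$-CW-complex of dimension $(d-1)(n-1)$.
\end{thm}

\begin{defn}
The \emph{Lie module} is the $\K\Sym_n$-module
\[\Lie_n\coloneqq H_{(d-1)(n-1)}(F(\R^d,n);\K).\]
\end{defn}

The name reflects Cohen's description of this module by Lie brackets \cite{Coh}. We use only two of its properties. The first is classical.

\begin{lem}\label{lem:free}
The module $\Lie_n$ is free over any subgroup of $\Sym_n$ which fixes a point.
\end{lem}

\begin{proof}
It suffices to treat $\Sym_{n-1}$. Translating the last point to the origin, we may replace $F(\R^d,n)$ by $F'=F(\R^d\setminus\{0\},n-1)$. Fix a unit vector $e\in\R^d$. For $\sigma\in\Sym_{n-1}$ put
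\begin{align*}
A_\sigma&=\{x\in F' : |x_{\sigma(i)}|=i\text{ for all }i\},\\
B_\sigma&=\{x\in F' : x_{\sigma(i)}=t_ie\text{ with }0<t_1<\cdots<t_{n-1}\}.
\end{align*}
Then $A_\sigma$ is a product of spheres, of total dimension $(d-1)(n-1)$, and $B_\sigma$ is a properly embedded submanifold of complementary dimension. The manifolds $A_\sigma$ and $B_\tau$ meet transversely in one point if $\sigma=\tau$, and are disjoint otherwise. So the classes $[A_\sigma]\in\Lie_n$ are linearly independent. The Poincar\'e polynomial of $F(\R^d,n)$ is $\prod_{i=1}^{n-1}(1+it^{d-1})$ \cite{Coh}, so $\dim\Lie_n=(n-1)!$. The $[A_\sigma]$ therefore form a basis, which $\Sym_{n-1}$ permutes freely.
\end{proof}

The second property allows us to move a class of top degree into $\Lie_n$.

\begin{lem}\label{lem:push}
Let $H\le\Sym_n$ and $N=(d-1)(n-1)$. If some class $u\in H^N(H;\K)$ is non-zero on $F(\R^d,n)$, then so is some class in $H^N(H;\Lie_n)$.
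\end{lem}

\begin{proof}
Write $F=F(\R^d,n)$, and let $C_*$ be the cellular chain complex over $\K$ of the model in Theorem~\ref{thm:model}. Let $A$ be a $\K H$-module. As $C_i$ is free and finitely generated, the norm map is an isomorphism from the coinvariants $(C_i^*\otimes A)_H$ to $\Hom_H(C_i,A)$. Since $C_i=0$ for $i>N$ and taking coinvariants is right exact, we obtain
\[H^N_H(F;A)\cong(\Lie_n^*\otimes A)_H.\]
The dual of the right-hand side is $\Hom_H(A,\Lie_n)$. We thus have a perfect pairing between $\Hom_H(A,\Lie_n)$ and $H^N_H(F;A)$, natural in $A$. Choose $f\colon\K\to\Lie_n$ with $\langle f,u|_F\rangle\ne0$. Naturality gives $\langle\mathrm{id},(f_*u)|_F\rangle=\langle f,u|_F\rangle$, so $f_*u$ is non-zero on $F$.
\end{proof}

\begin{defn}
Let $W_0$ be the trivial group and $T_0$ a point, and set
\[W_{k+1}\coloneqq(W_k\times W_k)\rtimes\Z/2\ \le\ \Sym_{2^{k+1}},\qquad T_{k+1}\coloneqq T_k\times T_k\times S^{d-1}.\]
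The group $W_k\times W_k$ acts on the first two factors of $T_{k+1}$. The generator of $\Z/2$ exchanges these factors and acts antipodally on the sphere. For $l\ge0$ define $W_k(l)\le W_k$ by
\[W_k(l)=W_k\quad(k\le l),\qquad W_k(l)=W_{k-1}(l)\times W_{k-1}(l)\quad(k>l).\]
\end{defn}

Thus $W_k$ is a Sylow $2$-subgroup of $\Sym_{2^k}$. It acts freely on the closed connected manifold $T_k$, which has dimension $N_k\coloneqq(d-1)(2^k-1)$. The subgroups $W_k(l)$ increase with $l$, starting from the trivial group. For $l\le k$ the group $W_k(l)$ is a product of $2^{k-l}$ copies of $W_l$, acting on disjoint sets of $2^l$ points.

There is a $W_k$-map $T_k\to F(\R^d,2^k)$ whose values are configurations in the open unit ball. To define it inductively, send two such configurations $x,y$ and a unit vector $v$ to the configuration consisting of the points $(x_i+v)/2$ followed by the points $(y_i-v)/2$.

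We shall build classes on $W_k$ with Steenrod's external square \cite[Chapter VII]{SE}. For a CW-complex $B$, put $D(B)=(B\times B\times S^\infty)/(\Z/2)$. The external square is a map $P\colon H^i(B;\F_2)\to H^{2i}(D(B);\F_2)$, natural in $B$, such that $P(0)=0$ and $P(f)$ restricts to $f\times f$ on $B\times B$. The transfer $\tr\colon H^i(B\times B;\F_2)\to H^i(D(B);\F_2)$ is also natural in $B$, and $\tr(f\times1)$ restricts to $f\times1+1\times f$. We have $BW_{k+1}=D(BW_k)$, and the classifying map of $T_{k+1}$ is the composite
\begin{equation}\label{eq:factor}
T_{k+1}/W_{k+1}\hookrightarrow D(T_k/W_k)\longrightarrow D(BW_k).
\end{equation}
Let $\chi\in H^1(W_{k+1};\F_2)$ be the character with kernel $W_k\times W_k$. On $T_{k+1}/W_{k+1}$ it is pulled back from the generator of $H^1(\R P^{d-1};\F_2)$. Classes over $\F_2$ will be regarded as classes over $\K$ by extension of scalars.

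\begin{lem}\label{lem:top}
For each $k\geq 0$ there is a class $u_k\in H^{N_k}(W_k;\K)$ which is non-zero on $T_k$, and a class $v_k\in H^{N_k}(W_k;\Lie_{2^k})$ which is non-zero on $F(\R^d,2^k)$.
\end{lem}

\begin{proof}
Put $u_0=1$ and $u_{k+1}=\chi^{d-1}P(u_k)$. The manifold $T_{k+1}/W_{k+1}$ fibres over $\R P^{d-1}$ with fibre $(T_k/W_k)^2$, and $\chi^{d-1}$ is Poincar\'e dual to a fibre. So the value of $u_{k+1}$ on the mod $2$ fundamental class equals the value of $u_k\times u_k$ on that of the fibre, which is $1$ by induction. Since $T_k$ maps equivariantly to $F(\R^d,2^k)$, the class $u_k$ is non-zero there too. Lemma~\ref{lem:push} now provides $v_k$.
\end{proof}

\begin{lem}\label{lem:vanishing}
For $1\le l\le k$ there is a finite set $S_{k,l}\subseteq H^{2^{k-l}d}(W_k;\F_2)$ with the following properties.
\begin{enumerate}
\item Each element of $S_{k,l}$ vanishes on $T_k$.
\item If $E$ is an elementary abelian $2$-group and $\rho\colon E\to W_k$ is a homomorphism, then the common zeros of $\rho^*S_{k,l}$ in $E_\K$ lie in the subspace $\big(\rho^{-1}W_k(l-1)\big)_\K$.
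\end{enumerate}
\end{lem}

\begin{proof}
We fix $l$ and use induction on $k$. For $k=l$ take $S_{l,l}=\{\chi^d\}$. This class vanishes on $T_l$ because $H^d(\R P^{d-1};\F_2)=0$, and (2) holds because $\ker\chi=W_l(l-1)$.

Given $S_{k,l}$, of degree $\delta=2^{k-l}d$, let
\[S_{k+1,l}\coloneqq\{\chi^{2\delta}\}\cup\{P(f),\ \tr(f^2\times1) : f\in S_{k,l}\}.\]
All these classes have degree $2\delta$. The first vanishes on $T_{k+1}$ since $2\delta\ge d$. The others vanish there by \eqref{eq:factor} and naturality, since each $f$ is zero on $T_k/W_k$.

Let $\rho\colon E\to W_{k+1}$, and let $x\in E_\K$ be a common zero of $\rho^*S_{k+1,l}$. From $\rho^*\chi(x)=0$ we get $x\in E'_\K$, where $E'=\rho^{-1}(W_k\times W_k)$. Let $\rho',\rho''\colon E'\to W_k$ be the components of $\rho$. For $f\in S_{k,l}$, let $a$ and $b$ be the values at $x$ of the pull-backs of $f$ by $\rho'$ and $\rho''$. Then $ab=0$ and $a^2+b^2=0$, so $a=b=0$. By induction $x$ lies in
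\[\big((\rho')^{-1}W_k(l-1)\big)_\K\cap\big((\rho'')^{-1}W_k(l-1)\big)_\K=\big(\rho^{-1}W_{k+1}(l-1)\big)_\K.\qedhere\]
\end{proof}

\section{Upper bounds}\label{sec:upper}

Estimates like the following are known; see \cite{Kal}, and \cite{BR} for surfaces. We include a proof because we need arbitrary local coefficients.

\begin{prop}\label{prop:dimension}
For every $G\le\Sym_n$, the space $F(M,n)/G$ has the homotopy type of a connected CW-complex of dimension at most $(d-1)n+1$.
\end{prop}

\begin{proof}
The space is connected since $d\ge2$. It covers $C(M,n)$, so we may assume that $G=\Sym_n$. Put $b=(d-1)n+1$, and note that $b\ge3$. By Wall's theorem \cite[Theorem E]{Wall}, it is enough to show that $H^i(C(M,n);A)=0$ for all $i>b$ and all local systems $A$.

Choose a proper Morse function $M\to[0,\infty)$ with finitely many critical points, distinct critical values and at most one local maximum, together with a complete gradient-like vector field. List the ascending manifolds $e_1,\ldots,e_t$ in decreasing order of critical value. They partition $M$ into embedded submanifolds $e_a\cong\R^{d_a}$. At most one $d_a$ is zero, and each union $e_1\cup\cdots\cup e_a$ is closed.

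The configurations with exactly $j_a$ points in $e_a$, for each $a$, form a submanifold
\[Q_j\cong\prod_aC(\R^{d_a},j_a)\subseteq C(M,n)\]
of codimension $c_j=\sum_a(d-d_a)j_a$. If $d_a\ge1$, the corresponding factor has homotopy dimension at most $(d_a-1)j_a$. This follows from Theorem~\ref{thm:model} when $d_a\geq2$, and the factor is contractible when $d_a=1$. If $d_a=0$ and $Q_j$ is non-empty, then $j_a\le1$ and the factor is a point. Hence a non-empty $Q_j$ has homotopy dimension at most $b-c_j$.

Let $U_w$ be the union of the $Q_j$ with $\sum_a aj_a\ge w$. A sufficiently small movement of a point cannot decrease the index $a$ of the cell containing it. Therefore $U_w$ is open, and $U_w\setminus U_{w+1}$ is the topological disjoint union of the $Q_j$ with $\sum_a aj_a=w$. By the Thom isomorphism, $H^i(U_w,U_{w+1};A)$ is a sum of groups $H^{i-c_j}(Q_j;A_j)$, where $A_j$ is $A$ twisted by the orientation system of the normal bundle. These groups vanish for $i>b$. The filtration is finite, so the claim follows.
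\end{proof}

For mixed configurations in Euclidean space we use the following inequality.

\begin{thm}[Dranishnikov \cite{Dra}]\label{thm:dra}
Let $X$ be a connected CW-complex, and let $f\colon X\to B\pi_1(X)$ classify its universal cover. Then $2\,\cat(X)\le\cat(f)+\dim X$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The first inequality follows from Proposition~\ref{prop:dimension}. For the second let $X=F(\R^d,n)/G$, which has a model of dimension $(d-1)(n-1)$. Since $d\ge3$, the natural map $X\to\prod_iC(\R^d,n_i)$ is an isomorphism on fundamental groups, both being $G$. So the classifying map $f$ factors up to homotopy through this product, which has a model of dimension $(d-1)(n-r)$. Thus $\cat(f)\le(d-1)(n-r)$, and
\[\TC(X)\le2\,\cat(X)\le(d-1)(n-r)+(d-1)(n-1).\qedhere\]
\end{proof}

\section{Lower bounds}\label{sec:lower}

Let $G=\Sym_{n_1}\times\cdots\times\Sym_{n_r}$ and $s=\sum_i\alpha(n_i)$. The binary expansions of the $n_i$ divide the $n$ points into $s$ \emph{blocks} of sizes $2^{k_1},\ldots,2^{k_s}$, each of a single colour. Put
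\[W\coloneqq\prod_{i=1}^sW_{k_i}\le G,\qquad W(l)\coloneqq\prod_{i=1}^sW_{k_i}(l),\qquad L\coloneqq\bigotimes_{i=1}^s\Lie_{2^{k_i}},\]
where $W$ acts on $L$ factor by factor. The group $W(0)$ is trivial, and the orbits of $W(l)$ on the $n$ points have at most $2^l$ elements.

The rank of an elementary abelian subgroup of $W$ can be as large as $n/2$. The next lemma shows that the support of $L$ is far smaller when $s$ is small; compare \cite{ELT}.

\begin{lem}\label{lem:small}
Let $E\le W$ be an elementary abelian subgroup whose orbits on the $n$ points have at most $2^l$ elements. Then $\dim V_E(L)\le sl$.
\end{lem}

\begin{proof}
Choose one point from each block, and let $E'\le E$ be the subgroup fixing all of them. Its index is at most $2^{sl}$. By Lemma~\ref{lem:free}, the module $L$ is free over the product of the stabilisers of the chosen points in the groups $W_{k_i}$, and hence over $E'$. Theorem~\ref{thm:varieties} gives $V_E(L)\cap E'_\K=\{0\}$. A closed cone which meets a linear subspace of codimension at most $sl$ only in the origin has dimension at most $sl$.
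\end{proof}

We also need a general position argument.

\begin{lem}\label{lem:generic}
Let $H$ be a finite group and $S\subseteq H^\delta(H;\K)$ a linear subspace, where $\delta>0$. Suppose given finitely many closed cones $V_i\subseteq(E_i)_\K$ of dimension at most $c$, where the $E_i$ are elementary abelian $2$-subgroups of $H$. Then there are $\zeta_1,\ldots,\zeta_c\in S$ such that each of their common zeros in any $V_i$ is a common zero of all of $S$.
\end{lem}

\begin{proof}
Once $\zeta_1,\ldots,\zeta_a$ are chosen, call an irreducible component of a set $V_i\cap\{\zeta_1=\cdots=\zeta_a=0\}$ \emph{bad} if some element of $S$ is not identically zero on it. We arrange inductively that all bad components have dimension at most $c-a$. The elements of $S$ which are zero on a given bad component form a proper subspace. As $\K$ is infinite, we can choose $\zeta_{a+1}$ outside these finitely many subspaces. Every new bad component is then a proper closed subset of an old one, and so has smaller dimension.

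For $a=c$, a bad component would be a cone of dimension zero, that is, the origin. But every element of $S$ is zero there. So no bad components remain.
\end{proof}

\begin{prop}\label{prop:clusters}
For every integer $j\ge0$,
\[\TC(F(M,n)/G)\ge(d-1)\Big(2n-2s-\frac{n}{2^j}\Big)-2^{j+1}sd.\]
\end{prop}

\begin{proof}
We apply Theorem~\ref{thm:support} to the cover $F(M,n)\to F(M,n)/G$ and the subgroup $H\coloneqq W\times W(j)$ of $G\times G$. Denote the two projections of $H$ by $\rho_1$ and $\rho_2$, and let $H$ act on $L$ through $\rho_1$.

\emph{The space $Z$ and the class $u$.} By definition $W(j)=W_{h_1}\times\cdots\times W_{h_t}$, where $h_b\le j$ and $\sum_b2^{h_b}=n$. At most $n/2^j$ of the $h_b$ equal $j$, and at most $s$ are smaller, so $t\le s+n/2^j$. For $l\le j$ we have $W(l)=\prod_bW_{h_b}(l)$. Let
\[Z\coloneqq\prod_{i=1}^sF(\R^d,2^{k_i})\times\prod_{b=1}^tT_{h_b}.\]
A choice of $s$ disjoint copies of $\R^d$ in $M$ gives a $W$-map from the first product to $F(M,n)$. A choice of $t$ disjoint copies gives a $W(j)$-map from the second. Hence there is an $H$-map $Z\to F(M,n)\times F(M,n)$. By Lemma~\ref{lem:top}, the class
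\[u\coloneqq v_{k_1}\times\cdots\times v_{k_s}\times u_{h_1}\times\cdots\times u_{h_t}\in H^N(H;L)\]
is non-zero on $Z$, which is condition (a). Its degree is
\[N=(d-1)(n-s)+(d-1)(n-t)\ge(d-1)\Big(2n-2s-\frac n{2^j}\Big).\]

\emph{The classes $\zeta$.} Let $\mathcal E$ be the finite set of subdiagonal elementary abelian subgroups of $H$. For $E\in\mathcal E$ put $E_l\coloneqq E\cap\rho_2^{-1}W(l)$. Since $\rho_2$ is injective on $E$, we have
\[1=E_0\le E_1\le\cdots\le E_j=E.\]
The map $\rho_1$ is also injective on $E$, and $\rho_1(E_l)$ is conjugate in $\Sym_n$ to $\rho_2(E_l)\le W(l)$. The orbits of $\rho_1(E_l)$ therefore have at most $2^l$ elements, and Lemma~\ref{lem:small} gives
\begin{equation}\label{eq:dim}
\dim V_{E_l}(L)\le sl.
\end{equation}

Fix $1\le l\le j$. For each $b$ with $h_b\ge l$ and each $f\in S_{h_b,l}$, pull the power $f^{2^{j-h_b}}$ back along the projection $H\to W(j)\to W_{h_b}$. All these classes have degree $2^{j-l}d$. Let $S_l$ be their span over $\K$. By Lemma~\ref{lem:vanishing}(1), every element of $S_l$ vanishes on $Z$. By Lemma~\ref{lem:vanishing}(2), the common zeros of $S_l$ in $E_\K$ lie in $(E_{l-1})_\K$. Here we use that $W_{h_b}(l-1)=W_{h_b}$ for the factors with $h_b<l$.

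By \eqref{eq:dim} and Lemma~\ref{lem:generic}, we can choose $\zeta_{l,1},\ldots,\zeta_{l,sl}\in S_l$ such that, for all $E\in\mathcal E$ at once,
\begin{equation}\label{eq:cut}
V_{E_l}(L)\cap\{\zeta_{l,1}=\cdots=\zeta_{l,sl}=0\}\ \subseteq\ V_{E_l}(L)\cap(E_{l-1})_\K=V_{E_{l-1}}(L).
\end{equation}
The equality is Theorem~\ref{thm:varieties}(3).

\emph{Conclusion.} Take all the classes $\zeta_{l,i}$ together. They satisfy condition (b). Applying \eqref{eq:cut} for $l=j,j-1,\ldots,1$ shows that their common zeros in $V_E(L)$ lie in $V_{E_0}(L)=\{0\}$, which is condition (c). The sum of their degrees is
\[\sum_{l=1}^jsl\cdot2^{j-l}d\ <\ 2^jsd\sum_{l=1}^\infty\frac l{2^l}=2^{j+1}sd.\]
Theorem~\ref{thm:support} gives the stated bound.
\end{proof}

For powers of two we can do without the classes $\zeta$.

\begin{prop}\label{prop:power}
If $n=2^k$, then $\TC(C(M,n))\ge(d-1)(2n-2-k)$.
\end{prop}

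\begin{proof}
Let $W'=W_{k-1}\times\cdots\times W_1\times W_0\le\Sym_{n-1}\le\Sym_n$, and take
\begin{gather*}
H=W_k\times W',\qquad Z=F(\R^d,n)\times T_{k-1}\times\cdots\times T_0,\\
u=v_k\times u_{k-1}\times\cdots\times u_0.
\end{gather*}
The coefficient module is $\Lie_n$, with $H$ acting through $W_k$. As before there is an $H$-map $Z\to F(M,n)\times F(M,n)$, where now the last point of the second configuration stays in a fixed position. The class $u$ is non-zero on $Z$ and has degree $(d-1)(n-1)+(d-1)(n-1-k)$.

Let $E\le H$ be subdiagonal and elementary abelian. Its second projection fixes a point, and hence so does its first. By Lemma~\ref{lem:free}, $\Lie_n$ is free over $E$, so $V_E(\Lie_n)=\{0\}$. Now apply Theorem~\ref{thm:support} with $c=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Since $s\le n$, we can choose $j\ge0$ with $2^j=\theta\sqrt{n/s}$ and $1/2<\theta\le1$. Using $d\le2(d-1)$, we get
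\[(d-1)\frac n{2^j}+2^{j+1}sd\le(d-1)\Big(\frac1\theta+4\theta\Big)\sqrt{sn}\le5(d-1)\sqrt{sn}.\]
The first statement now follows from Proposition~\ref{prop:clusters}. The second is Proposition~\ref{prop:power}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:main} and~\ref{cor:colours}]
We have $\alpha(n_i)\le\log_2(1+n_i)$, so concavity of the logarithm gives
\[s\le r\log_2(1+n/r).\]
Taking $r=1$ in this inequality and in Theorems~\ref{thm:upper} and~\ref{thm:lower} proves Corollary~\ref{cor:main}. If $r/n\to0$, then $s/n\to0$, and the same theorems give $\TC(F(\R^d,n)/G_n)\sim2(d-1)n$. The converse follows from the second inequality of Theorem~\ref{thm:upper}.
\end{proof}

\begin{rem}
We do not know the true order of the error term in Corollary~\ref{cor:main}. It is $O(d\log n)$ along the powers of two. For general $n$, the square root in our bound comes from balancing the degree lost by forming clusters of size $2^j$ against the degrees of the classes $\zeta_{l,i}$.
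\end{rem}

\section{Higher topological complexity}\label{sec:higher}

For $m\ge2$, Rudyak's invariant $\TC_m(X)$ is defined by replacing the endpoint map with the map $X^I\to X^m$ which evaluates a path at $m$ equally spaced times $0=t_1<\cdots<t_m=1$ \cite{Rud}. A connected CW-complex satisfies $\TC_m(X)\le m\dim X$ \cite{BGRT}.

Let $\tilde X\to X$ and $G$ be as in Section~\ref{sec:tc}. Call a subgroup of $G^m$ subdiagonal if it is conjugate to a subgroup of the diagonal $\Delta\le G^m$.

\begin{thm}\label{thm:highersupport}
Theorem~\ref{thm:support} remains true with $G\times G$, $\tilde X\times\tilde X$ and $\TC(X)$ replaced by $G^m$, $\tilde X^m$ and $\TC_m(X)$.
\end{thm}

\begin{proof}
In the proof of Lemma~\ref{lem:join}, write $\tilde x_a=g_a\gamma(t_a)$ and use the coset $(g_1,\ldots,g_m)\Delta$; compare \cite{FO}. This gives a $G^m$-map from $\tilde X^m$ to the join of $\TC_m(X)+1$ copies of $G^m/\Delta$, whose stabilisers are subdiagonal. The existence of such a map is the only property of topological complexity used in the proof of Theorem~\ref{thm:support}.
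\end{proof}

\begin{thm}\label{thm:higher}
Let $G=\Sym_{n_1}\times\cdots\times\Sym_{n_r}$ and $s=\sum_i\alpha(n_i)$. Then
\[(d-1)\big(m(n-s)-5\sqrt{sn}\,\big)\le\TC_m(F(M,n)/G)\le m\big((d-1)n+1\big).\]
If $n=2^k$, then also
\[\TC_m(C(M,n))\ge(d-1)\big(m(n-1)-k\big).\]
\end{thm}

\begin{proof}
The upper bound follows from Proposition~\ref{prop:dimension}. For the lower bounds, start from the data $H$, $Z$, $u$ in the proof of Proposition~\ref{prop:clusters} or~\ref{prop:power}. Put $T=\prod_iT_{k_i}$ and $w=u_{k_1}\times\cdots\times u_{k_s}$, and replace these data by
\[H\times W^{m-2},\qquad Z\times T^{m-2},\qquad u\times w\times\cdots\times w.\]
Pull back the coefficient module and the classes $\zeta$ along the projection to $H$. Conditions (a) and (b) continue to hold. The projection maps each subdiagonal subgroup of $H\times W^{m-2}$ isomorphically onto a subdiagonal subgroup of $H$, so (c) holds too. The degree of $u$ has increased by $(m-2)(d-1)(n-s)$. Theorem~\ref{thm:highersupport} therefore gives the bounds of Theorem~\ref{thm:lower} increased by this amount.
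\end{proof}

\begin{cor}
With an absolute implied constant,
\[\TC_m(C(M,n))=m(d-1)n+O\big(d\sqrt{n\log n}+md\log n\big).\]
\end{cor}

\begin{thebibliography}{99}

\bibitem{BGRT} I. Basabe, J. Gonz\'alez, Yu. B. Rudyak and D. Tamaki, \emph{Higher topological complexity and its symmetrization}, Algebr. Geom. Topol. 14 (2014).

\bibitem{Ben} D. J. Benson, \emph{Representations and cohomology II: Cohomology of groups and modules}, Cambridge University Press, 1991.

\bibitem{BC} D. J. Benson and J. F. Carlson, \emph{Projective resolutions and Poincar\'e duality complexes}, Trans. Amer. Math. Soc. 342 (1994).

\bibitem{Bi1} A. Bianchi, \emph{On the homology of the commutator subgroup of the pure braid group}, Proc. Amer. Math. Soc. 149 (2021).

\bibitem{Bi2} A. Bianchi, \emph{An upper bound on the topological complexity of discriminantal varieties}, arXiv:2010.09615.

\bibitem{BR} A. Bianchi and D. Recio-Mitter, \emph{Topological complexity of unordered configuration spaces of surfaces}, arXiv:1712.07068.

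\bibitem{BLZ} P. V. M. Blagojevi\'c, W. L\"uck and G. M. Ziegler, \emph{Equivariant topology of configuration spaces}, J. Topol. 8 (2015); arXiv:1207.2852.

\bibitem{BZ} P. V. M. Blagojevi\'c and G. M. Ziegler, \emph{Convex equipartitions via equivariant obstruction theory}, Israel J. Math. 200 (2014).

\bibitem{Coh} F. R. Cohen, \emph{The homology of $\mathcal C_{n+1}$-spaces, $n\ge0$}, in: The homology of iterated loop spaces, Lecture Notes in Math. 533, Springer, 1976.

\bibitem{CHN} F. R. Cohen, D. J. Hemmer and D. K. Nakano, \emph{The Lie module and its complexity}, arXiv:1503.01545.

\bibitem{Dra} A. Dranishnikov, \emph{An upper bound on the LS-category in presence of the fundamental group}, arXiv:1806.04475.

\bibitem{ELT} K. Erdmann, K. J. Lim and K. M. Tan, \emph{The complexity of the Lie module}, arXiv:1108.3128.

\bibitem{Far} M. Farber, \emph{Topological complexity of motion planning}, Discrete Comput. Geom. 29 (2003).

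\bibitem{FG} M. Farber and M. Grant, \emph{Topological complexity of configuration spaces}, Proc. Amer. Math. Soc. 137 (2009).

\bibitem{FGLO} M. Farber, M. Grant, G. Lupton and J. Oprea, \emph{Bredon cohomology and robot motion planning}, arXiv:1711.10132.

\bibitem{FO} M. Farber and J. Oprea, \emph{Higher topological complexity of aspherical spaces}, arXiv:1902.10696.

\bibitem{FTY} M. Farber, S. Tabachnikov and S. Yuzvinsky, \emph{Topological robotics: motion planning in projective spaces}, Int. Math. Res. Not. (2003), no. 34.

\bibitem{FY} M. Farber and S. Yuzvinsky, \emph{Topological robotics: subspace arrangements and collision free motion planning}, Amer. Math. Soc. Transl. Ser. 2, 212 (2004).

\bibitem{GLO} M. Grant, G. Lupton and J. Oprea, \emph{New lower bounds for the topological complexity of aspherical spaces}, arXiv:1309.4192.

\bibitem{GR} M. Grant and D. Recio-Mitter, \emph{Topological complexity of subgroups of Artin's braid groups}, arXiv:1607.04830.

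\bibitem{Hung} N. H. V. Hung, \emph{The mod $2$ equivariant cohomology algebras of configuration spaces}, Pacific J. Math. 143 (1990).

\bibitem{Kal} S. Kallel, \emph{Symmetric products, duality and homological dimension of configuration spaces}, Geom. Topol. Monogr. 13 (2008).

\bibitem{Kar} R. N. Karasev, \emph{The genus and the category of configuration spaces}, Topology Appl. 156 (2009).

\bibitem{Roth} F. Roth, \emph{On the category of Euclidean configuration spaces and associated fibrations}, Geom. Topol. Monogr. 13 (2008).

\bibitem{Rud} Yu. B. Rudyak, \emph{On higher analogs of topological complexity}, Topology Appl. 157 (2010).

\bibitem{Sch} A. S. Schwarz, \emph{The genus of a fiber space}, Amer. Math. Soc. Transl. Ser. 2, 55 (1966).

\bibitem{SE} N. E. Steenrod and D. B. A. Epstein, \emph{Cohomology operations}, Ann. of Math. Studies 50, Princeton University Press, 1962.

\bibitem{Wall} C. T. C. Wall, \emph{Finiteness conditions for CW-complexes}, Ann. of Math. 81 (1965).

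\end{thebibliography}

\end{document}
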